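\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\der}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calR}{\mathcal R}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\dotT}{\dot T^*}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Generic instability of time-periodic wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

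\begin{document}
\begin{abstract}
We consider wave equations with smooth time-periodic coefficients on a closed manifold. In one space dimension the theory of circle maps shows that they generically have solutions of unbounded energy. We prove this in every dimension, with faster than linear growth, for a set of metrics that is open and dense in the $C^\infty$ topology. The fundamental group is assumed to be finite or to have infinitely many conjugacy classes, which is automatic up to dimension three. The main step is a smooth closing lemma for null geodesics, proved using the homology of spaces of closed causal curves. It also shows that every stable metric is a limit of null incomplete metrics with exponentially growing waves.
\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

Let $\Sigma$ be a closed connected manifold of dimension $d\ge1$, and consider a wave equation on $\R\times\Sigma$ whose coefficients are smooth and periodic in time. It is called stable if every solution with finite initial energy has bounded energy for $t\ge0$. A static medium is stable, whereas a periodic modulation can feed energy into the wave by parametric resonance. For linear Hamiltonian systems with finitely many degrees of freedom, such as Hill's equation, there are open sets of stable systems. The question addressed here is whether this can happen for wave equations, or whether instability is generic.

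For $d=1$ the answer comes from the dynamics of the light rays. They define circle diffeomorphisms, a generic circle diffeomorphism has an attracting periodic orbit, and waves are blueshifted exponentially along this orbit; see \cite{Cooper,LlavePetrov} for a string with a moving end. The same mechanism makes Lorentzian two-tori incomplete \cite{CarriereRozoy}. Colin de Verdi\`ere and Le Bihan \cite{CdVLB} show, by an argument of Ghys, that it occurs for an open and dense set of metrics on the two-torus, and they list the extension of their results to higher dimensions as an open problem. For $d\ge2$ there are constructions of unstable equations with moving obstacles \cite{PopovRangelov}, periodic metrics \cite{ColombiniRauch} and periodic potentials \cite{CPR}, but we know of no genericity theorem. The obstacle is that a closed light ray has to be created by a $C^\infty$-small perturbation. Smooth closing lemmas are available for certain conservative systems in low dimensions \cite{Irie,AsaokaIrie} and for special systems in higher dimensions \cite{CDPT,CineliSeyfaddini}, and they do not cover this situation. Results on generic energy growth for particles in periodic potentials, such as \cite{DLS}, start from a hyperbolic closed geodesic with a homoclinic orbit.

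We show that instability is generic in all dimensions. No assumption is made on the dynamics of the rays or on the size of the modulation.

Put $M=(\R/\Z)\times\Sigma$. Let $\calM$ be the set of smooth Lorentzian metrics on $M$ for which the slices $\{t\}\times\Sigma$ are spacelike and $\partial_t$ is timelike, with the $C^\infty$ topology. These are the metrics
\begin{equation}\label{eq:metric}
 g=N^2\,\der t^2-h(\der x+w\,\der t,\der x+w\,\der t),\qquad |w|_h<N,
\end{equation}
where the lapse $N$, the vector field $w$ and the Riemannian metric $h$ on $\Sigma$ depend periodically on $t$. For real $\alpha,V\in C^\infty(M)$ we study the equation $Pu=0$ on $\R\times\Sigma$, where
\begin{equation}\label{eq:P}
 Pu=e^{-\alpha}\Div_g(e^{\alpha}\grad_g u)+Vu .
\end{equation}
This includes the wave and Klein--Gordon operators of $g$. Let $\calH=H^1(\Sigma)\oplus L^2(\Sigma)$, and define the energy and its largest amplification over $n$ periods by
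\begin{gather*}
 E_u(t)=\|\partial_tu(t)\|_{L^2}^2+\|\nabla u(t)\|_{L^2}^2,\\
 \calE(n)=\sup\{E_u(n):Pu=0,\ \|(u(0),\partial_tu(0))\|_{\calH}\le1\}.
\end{gather*}
By the uniform boundedness principle, $P$ is stable if and only if $\calE$ is bounded.

We need one topological hypothesis.

\begin{assumption}\label{ass:A}
The group $\pi_1(\Sigma)$ is finite or has infinitely many conjugacy classes.
\end{assumption}

This holds if $\pi_1(\Sigma)$ is residually finite, because the number of conjugacy classes of a finite group tends to infinity with its order. It therefore holds whenever $d\le3$, by \cite{Hempel} and geometrisation. We know of no closed manifold for which it fails.

We call a set $\calN\subset\calM$ \emph{lapse invariant} if it is preserved by all changes of $N$ in \eqref{eq:metric} that respect $|w|_h<N$. One example is $\calM$ itself.

\begin{theorem}[Generic instability]\label{thm:main}
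Let Assumption~\ref{ass:A} be satisfied and let $\calN\subset\calM$ be lapse invariant. There is an open and dense subset $\mathcal O$ of $\calN$ such that, for every $g\in\mathcal O$ and all $\alpha,V$,
\begin{equation}\label{eq:summable}
 \sum_{n\ge1}\calE(n)^{-1}<\infty .
\end{equation}
For these operators the solutions with Cauchy data in a residual subset of $\calH$ satisfy
\[
 \limsup_{n\to\infty}\frac{E_u(n)}{n\log n}=\infty .
\]
In particular, the stable metrics are nowhere dense in $\calN$.
\end{theorem}

Only one scalar coefficient has to be perturbed, so the theorem applies to isotropic media.

\begin{corollary}\label{cor:isotropic}
Let $(\Sigma,h)$ be a Riemannian manifold satisfying Assumption~\ref{ass:A}. For every $\omega>0$ the equation
\[
 \partial_t^2u=\Div_h\big(c(\omega t,x)^2\grad_hu\big)
\]
is unstable for an open and dense set of positive functions $c\in C^\infty(M)$. For $c$ in a residual set, the frequencies $\omega$ at which it is stable are nowhere dense in $(0,\infty)$.
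\end{corollary}

These results follow from a statement about light rays. Let $\gamma(r)=(t(r),x(r))$ be a future-directed, affinely parametrised null geodesic, and put $\xi=-\dot\gamma^\flat|_{T\Sigma}$. Then
\begin{equation}\label{eq:affine}
 \frac{\der t}{\der r}=\frac{|\xi|_h}{N},
\end{equation}
and $(x,\xi)$, as a function of $t$, solves Hamilton's equations for
\begin{equation}\label{eq:H}
 H(t,x,\xi)=N|\xi|_h-\xi(w).
\end{equation}
The time-one map $\phi_g$ of this system acts on $\dotT\Sigma=T^*\Sigma\setminus0$ and commutes with positive dilations of the fibres. The largest blueshift over $n$ periods is
\[
 m_g(n)=\sup_{\rho\in\dotT\Sigma}\frac{|\phi_g^n(\rho)|}{|\rho|}.
\]
A standard Gaussian beam argument, recalled in Appendix~\ref{app:beams}, gives a constant $c>0$ with
\begin{equation}\label{eq:beam}
 \calE(n)\ge c\,m_g(n)\qquad\text{for all }n\ge0.
\end{equation}

A solution of $\phi_g^n(\rho)=\mu\rho$ with $n\ge1$ and $\mu>0$ is a \emph{closed null geodesic} of $M$ with \emph{multiplier} $\mu$. It is \emph{periodic} if $\mu=1$. It is \emph{non-degenerate} if the map induced by $\phi_g^n$ on $S^*\Sigma=\dotT\Sigma/\R_+$ has a derivative without eigenvalue $1$ at the corresponding fixed point.

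\begin{theorem}[Closing of null geodesics]\label{thm:closing}
Let Assumption~\ref{ass:A} be satisfied, and let $g\in\calM$ be such that
\begin{equation}\label{eq:divergent}
 \sum_{n\ge0}m_g(n)^{-1}=\infty .
\end{equation}
Then $g+s\,\der t^2$ has a periodic null geodesic for arbitrarily small values of $s>0$.
\end{theorem}

Let $\calR\subset\calM$ be the set of metrics that have a non-degenerate closed null geodesic with multiplier greater than one.

\begin{corollary}\label{cor:resonance}
The set $\calR$ is open. Its metrics are future null incomplete, and $\calE(n)$ grows exponentially for them. Under Assumption~\ref{ass:A}, every $g$ satisfying \eqref{eq:divergent} is a $C^\infty$ limit of metrics $g+f_k\,\der t^2\in\calR$. This applies in particular if $P$ is stable, or if $\calE(n)=O(n\log n)$.
\end{corollary}

\begin{remark}
We do not prove that $\calR$ is dense when $d\ge2$. Genericity of exponential growth, and of incompleteness, is therefore not settled here. On an open set disjoint from $\calR$, should one exist, we obtain only \eqref{eq:summable}. Section~\ref{sec:example} shows that \eqref{eq:divergent} cannot be replaced in Theorem~\ref{thm:closing} by $m_g(n)=O(n^{1+\delta})$ for any $\delta>0$.
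\end{remark}

The proof replaces the rotation number of a circle map by the set of homology classes of the free loop space that can be represented by causal curves closing after $n$ periods. The principle that such invariants are monotone, and change only when a periodic orbit appears, goes back to Givental \cite{Givental}; see \cite{UljarevicZhang} for a Floer-theoretic version and \cite{EP} for the comparison of iterates in the resulting order. Closing orbits by forcing a monotone invariant to change is the strategy of Irie \cite{Irie}. The new step is Lemma~\ref{lem:transfer}: under \eqref{eq:divergent}, an arbitrarily small widening of the light cones eventually saves a whole period, for all homology classes at once.

Section~\ref{sec:loops} introduces the invariants and proves their monotonicity. Theorem~\ref{thm:closing} is proved in Section~\ref{sec:closing}. In Section~\ref{sec:perturb} we perturb the resulting geodesic and deduce the remaining statements.

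\subsection{Notation and conventions}
We fix an auxiliary Riemannian metric on $\Sigma$. It defines $\dist$, the Sobolev norms, and all norms $|\cdot|$ written without a subscript. The space of continuous loops $\R/\Z\to\Sigma$, with the uniform topology, is denoted by $\Lambda$. Homology is singular homology with rational coefficients, summed over all degrees.

\section{Causal loops and averaged null-positive variations}\label{sec:loops}

Fix $g\in\calM$. The metric $g_s=g+s\,\der t^2$ has the same $h$ and $w$ as $g$, and its lapse is $N_s=(N^2+s)^{1/2}$. Given $b=(b_1,\ldots,b_n)\in[0,\infty)^n$, we equip the slab $[j-1,j]\times\Sigma$ with the metric $g_{b_j}$.

Let $\Lambda(b)$ be the set of Lipschitz curves $x:[0,n]\to\Sigma$ with $x(0)=x(n)$ whose graph is causal, that is,
\[
 |\dot x+w|_h\le N_{b_j}\quad\text{almost everywhere on }[j-1,j],\qquad j=1,\ldots,n.
\]
Rescaling $[0,n]$ to $[0,1]$ makes $\Lambda(b)$ a subspace of $\Lambda$. We define
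\[
 I(b)=\operatorname{im}\big(H_*(\Lambda(b))\to H_*(\Lambda)\big),\qquad
 I_n(s)=I(\underbrace{s,\ldots,s}_{n}).
\]

\subsection{A finite-dimensional model}
Fix $n$ and $B>0$, and let $b\in[0,B]^n$. By the inverse function theorem and compactness, there is $R>0$, smaller than the injectivity radius of $\Sigma$, with the following property. For $s$ in a neighbourhood of $[0,B]$, any points $p=(t,x)$ and $q=(t',x')$ with $|t-t'|<R$ and $\dist(x,x')<R$ are joined by a unique short $g_s$-geodesic $\gamma:[0,1]\to\R\times\Sigma$, which depends smoothly on $(s,p,q)$. Put
\[
 \Gamma(s,p,q)=\frac12\int_0^1g_s(\dot\gamma,\dot\gamma)\,\der r .
\]
Causal graphs have uniformly bounded speed. Choose an integer $\ell\ge2$ so large that in time $1/\ell<R$ they move by at most $R/2$ and stay in the normal neighbourhood of their initial point just described. If $t'-t=1/\ell$, then a causal curve from $p$ to $q$ exists exactly when $\Gamma(s,p,q)\ge0$, and in that case $\gamma$ is one. This is the local description of causality in a normal neighbourhood; see \cite{Chrusciel}.

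Let $L=n\ell$ and $t_i=i/\ell$. With the convention $x_0=x_L$, set
\[
 \Omega=\{(x_1,\ldots,x_L)\in\Sigma^L:\dist(x_{i-1},x_i)<R\text{ for all }i\}.
\]
If $[t_{i-1},t_i]\subset[j-1,j]$, put
$\Gamma_i(b,x)=\Gamma\big(b_j,(t_{i-1},x_{i-1}),(t_i,x_i)\big)$. The set
\[
 X(b)=\{x\in\Omega:\Gamma_i(b,x)\ge0\text{ for all }i\}
\]
is compact, since its points satisfy $\dist(x_{i-1},x_i)\le R/2$.

Joining consecutive points by shortest geodesics of the auxiliary metric defines $\iota:\Omega\to\Lambda$. Evaluation at the times $t_i$ defines $e:\Lambda(b)\to X(b)$. The map $e$ has a continuous right inverse, obtained by joining the points with the causal geodesics $\gamma$. Each loop in $\Lambda(b)$ is pointwise within distance $R$ of its image under $\iota\circ e$, so $\iota\circ e$ is homotopic to the inclusion. Hence
\begin{equation}\label{eq:model}
 I(b)=\operatorname{im}\big(\iota_*:H_*(X(b))\to H_*(\Lambda)\big).
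\end{equation}

\begin{lemma}\label{lem:basic}
The spaces $I(b)$ have the following properties.
\begin{enumerate}
\item Each $I(b)$ is finite-dimensional.
\item For $s\ge0$, each class in $H_*(\Lambda)$ belongs to $I_n(s)$ for all sufficiently large $n$.
\item There is $T\ge1$ such that, for all $n\ge1$ and $s\in[0,1]$,
\[
 I_{n+1}(s)\subset I(\underbrace{s,\ldots,s}_{n-1},T).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The set $X(b)$ lies in a compact submanifold with boundary of $\Omega$, so (1) follows from \eqref{eq:model}.

Approximation by broken geodesics represents any class by a cycle of loops with a common Lipschitz constant. When traversed in time $n$, these loops have speed $O(1/n)$. They are causal for large $n$ because $|w|_h<N$. This gives (2).

For (3), traverse the part of a loop over $[n-1,n+1]$ at twice its speed, during $[n-1,n]$. The new speed is bounded independently of $n$ and $s$, so this part is causal for $g_T$ if $T$ is large. The reparametrisation is homotopic to the identity of the circle, and therefore acts trivially on $H_*(\Lambda)$.
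\end{proof}

\subsection{Monotonicity}
A \emph{$b$-orbit} is a continuous curve $(x,\xi):[0,n]\to\dotT\Sigma$ which on each interval $[j-1,j]$ solves Hamilton's equations for the Hamiltonian \eqref{eq:H} of $g_{b_j}$. We call it \emph{periodic} if its endpoints agree. For a $b$-orbit and $v\in\R^n$, put
\begin{equation}\label{eq:A}
 A(v)=\sum_{j=1}^nv_jA_j,\qquad A_j=\frac12\int_{j-1}^j\frac{|\xi|_h}{N_{b_j}}\,\der t .
\end{equation}
By \eqref{eq:affine}, $A(v)$ is half the integral along the ray of the metric variation in the direction $v$. This covector, and the notion of an averaged null-positive variation, are those of \cite{Strohmaier}, where they describe the singularities of Cauchy evolution as a function of the metric.

If all $v_j\ge0$, then $\Lambda(b)\subset\Lambda(b+v)$. The next proposition shows that positivity on average suffices for the corresponding inclusion in homology, and that it is needed only on periodic orbits.

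\begin{proposition}\label{prop:monotone}
Let $b^0,b^1\in[0,\infty)^n$, $v=b^1-b^0$ and $b^\sigma=b^0+\sigma v$. Suppose that $A(v)>0$ for every $\sigma\in[0,1]$ and every periodic $b^\sigma$-orbit. Then $I(b^0)\subset I(b^1)$.
\end{proposition}

\begin{proof}
Use one finite-dimensional model for the whole segment, and regard the $\Gamma_i$ as functions of $(\sigma,x)$. The set
\[
 Z=\{(\sigma,x):0\le\sigma\le1,\ x\in X(b^\sigma)\}
\]
is compact. Fix a point of $Z$, and call $i$ \emph{active} if $\Gamma_i$ vanishes there. For active $i$ the connecting geodesic is null, and it has a nowhere vanishing spatial covector $\xi_i(t)$, $t\in[t_{i-1},t_i]\subset[j-1,j]$. A geodesic is a critical point of the integral defining $\Gamma$. The first variation formula and \eqref{eq:affine} therefore give
\begin{equation}\label{eq:variation}
 \der\Gamma_i=\xi_i(t_{i-1})\cdot\der x_{i-1}-\xi_i(t_i)\cdot\der x_i
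 +\frac{v_j}2\Big(\int_{t_{i-1}}^{t_i}\frac{|\xi_i|_h}{N_{b_j^\sigma}}\,\der t\Big)\der\sigma .
\end{equation}

We claim that some tangent vector $Y$ satisfies
\begin{equation}\label{eq:inward}
 \der\sigma(Y)=1,\qquad \der\Gamma_i(Y)>0\quad\text{for all active }i.
\end{equation}
Otherwise the separation theorem shows that zero lies in the convex hull of these covectors. There are then $\lambda_0,\ldots,\lambda_L\ge0$, not all zero and with $\lambda_i=0$ for inactive $i\ge1$, such that
\[
 \lambda_0\,\der\sigma+\sum_{i=1}^L\lambda_i\,\der\Gamma_i=0 .
\]
Some $\lambda_i$ with $i\ge1$ must be positive. The $\der x_i$ component shows that $\lambda_{i+1}$ is then positive too, with the indices $1,\ldots,L$ read cyclically, and that the final value of $\lambda_i\xi_i$ equals the initial value of $\lambda_{i+1}\xi_{i+1}$. Thus all indices are active. By homogeneity the curves $\lambda_i\xi_i$ solve Hamilton's equations, so they join to form a periodic $b^\sigma$-orbit. For this orbit the $\der\sigma$ component reads $\lambda_0+A(v)=0$. This contradicts the hypothesis and proves the claim.

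Condition \eqref{eq:inward} is convex in $Y$. An extension of $Y$ with $\der\sigma(Y)=1$ satisfies it at all nearby points, since inactive indices stay inactive. A partition of unity now gives a smooth vector field near $Z$ that satisfies \eqref{eq:inward} at every point of $Z$. Its forward trajectories cannot leave $Z$ before $\sigma=1$. The flow is therefore a homotopy in $\Omega$ from the inclusion of $X(b^0)$ to a map with values in $X(b^1)$, and \eqref{eq:model} completes the proof.
\end{proof}

\section{Closing of null geodesics}\label{sec:closing}

Lemma~\ref{lem:basic}(3) saves one period at the cost of a large widening of the cones in the last slab. We now trade this for a small widening in all slabs. Write $m_s=m_{g_s}$.

\begin{lemma}\label{lem:transfer}
There is $C>0$, depending only on $g$, such that for $0\le\eta<\varepsilon\le1$ and $n\ge2$,
\[
 (\varepsilon-\eta)\sum_{k=0}^{n-2}m_\eta(k)^{-1}\ge C
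 \quad\Longrightarrow\quad I_{n+1}(\eta)\subset I_n(\varepsilon).
\]
\end{lemma}

\begin{proof}
Let $T$ be as in Lemma~\ref{lem:basic}. By homogeneity and compactness, $\frac{\der}{\der t}\log|\xi|$ is bounded along all $b$-orbits with $b\in[0,T]^n$, uniformly in $n$. Hence there is $K\ge1$, independent of $n$, such that
\begin{equation}\label{eq:comparable}
 K^{-1}|\xi(t)|\le A_j\le K|\xi(t)|,\qquad t\in[j-1,j],
\end{equation}
on all these orbits. Take $C=2K^2T$. Put $T_0=T$ and, for $j=1,\ldots,n-1$,
\[
 \delta_j=\frac{\varepsilon-\eta}{2K^2\,m_\eta(n-1-j)},\qquad
 T_j=\max(T_{j-1}-\delta_j,\varepsilon).
\]
The hypothesis says that $\sum_j\delta_j\ge T$, so $T_{n-1}=\varepsilon$. Consider the vectors
\[
 b^{(j)}=(\underbrace{\varepsilon,\ldots,\varepsilon}_{j},\underbrace{\eta,\ldots,\eta}_{n-1-j},T_j),
 \qquad j=0,\ldots,n-1 .
\]

Along the segment from $b^{(j-1)}$ to $b^{(j)}$ only the entries $j$ and $n$ change, and the metric on $[j,n-1]\times\Sigma$ is exactly $g_\eta$. Every orbit for a parameter on this segment therefore satisfies
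\[
 |\xi(n-1)|\le m_\eta(n-1-j)\,|\xi(j)|.
\]
By \eqref{eq:comparable}, $A_n\le K^2m_\eta(n-1-j)A_j$. For $v=b^{(j)}-b^{(j-1)}$ it follows that
\[
 A(v)\ge(\varepsilon-\eta)A_j-\delta_jA_n\ge\tfrac12(\varepsilon-\eta)A_j>0 .
\]
Lemma~\ref{lem:basic}(3) and Proposition~\ref{prop:monotone} now give
\[
 I_{n+1}(\eta)\subset I(b^{(0)})\subset I(b^{(1)})\subset\cdots\subset I(b^{(n-1)})=I_n(\varepsilon).\qedhere
\]
\end{proof}

The order of the steps matters. Widening the earliest slab first leaves the metric unchanged between that slab and the last one, so no bound on the blueshift of the widened metrics is required.

\begin{proof}[Proof of Theorem~\ref{thm:closing}]
We first arrange that $H_*(\Lambda)$ is infinite-dimensional. If $\pi_1(\Sigma)$ has infinitely many conjugacy classes, this already holds in degree zero. If $\pi_1(\Sigma)$ is finite, we pass to the universal cover of $\Sigma$. This does not change $m_g$, and periodic null geodesics project to periodic null geodesics. We then use Sullivan's theorem that the free loop space of a closed simply connected manifold of positive dimension has nonzero rational homology in infinitely many degrees \cite{Sullivan,VPS}.

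Suppose that for some $\varepsilon\in(0,1]$ none of the metrics $g_s$ with $0<s\le\varepsilon$ has a periodic null geodesic. By \eqref{eq:divergent} there is $n_0\ge2$ with
\[
 \varepsilon\sum_{k=0}^{n_0-2}m_0(k)^{-1}>C .
\]
Each $m_s(k)$ is continuous in $s$. We can therefore fix $\eta\in(0,\varepsilon)$ for which Lemma~\ref{lem:transfer} applies with $n=n_0$, and hence with every $n\ge n_0$.

On the segment from $(\varepsilon,\ldots,\varepsilon)$ to $(\eta,\ldots,\eta)$ there are no periodic orbits, so the hypothesis of Proposition~\ref{prop:monotone} holds vacuously. Together with Lemma~\ref{lem:transfer} this yields
\[
 I_{n+1}(\varepsilon)\subset I_{n+1}(\eta)\subset I_n(\varepsilon),\qquad n\ge n_0 .
\]
Lemma~\ref{lem:basic}(2) then gives $H_*(\Lambda)=I_{n_0}(\varepsilon)$. This space is finite-dimensional by Lemma~\ref{lem:basic}(1), a contradiction.
\end{proof}

\subsection{Failure without the divergence condition}\label{sec:example}

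Let $\Sigma=\R/\Z$ and $h=\der x^2$. For odd $p\ge3$ put $\beta(y)=\frac12\sin^p(2\pi y)$, and define $g\in\calM$ by
\[
 N-w=1+\beta(x-t),\qquad N+w=1-\beta(x+t).
\]
In the coordinates $y=x\mp t$ the two families of rays solve $\dot y=\beta(y)$, $\dot\xi=-\beta'(y)\xi$. At the zeros of $\beta$ the covector is constant. Elsewhere $\beta(y)\xi$ is constant, and $|\beta(y)|^{-(p-1)/p}$ has bounded time derivative. Thus
\[
 m_g(n)=O\big(n^{p/(p-1)}\big).
\]

For $g_s$ each of the two time-one maps has the form $y\mapsto y+B(y)+s\,G(s,y)$. Here $G$ is smooth and nowhere zero, and $B$ has the same zeros as $\beta$, each of order $p$. Since $B$ changes sign, the map has a fixed point for small $s>0$, so all its periodic points are fixed. At a fixed point $|B(y)|$ is comparable to $s$. Hence $|B'(y)|$ is comparable to $s^{1-1/p}$, which dominates $s\,\partial_yG$. The derivative of the map, which is the reciprocal of the multiplier, is therefore different from one. So $g_s$ has no periodic null geodesic for small $s>0$.

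\section{Perturbation of a closed null geodesic}\label{sec:perturb}

\begin{proposition}\label{prop:perturb}
If $g\in\calM$ has a periodic null geodesic, then there are arbitrarily $C^\infty$-small changes of its lapse that produce a metric in $\calR$.
\end{proposition}

\begin{proof}
Replacing $N$ by $N+F$ adds $F(t,x)|\xi|_h$ to the Hamiltonian. Let $(x(t),\xi(t))$ be the given orbit, and let $n$ be the least integer period of its image in $S^*\Sigma$. The multiplier over this period is a positive root of unity, so it equals one.

For $0<k<n$ the orbit and its time translate by $k$ are different solutions of the same equation on $S^*\Sigma$. The velocity $\dot x$ determines the direction of $\xi$, so the times with $x(t+k)=x(t)$ are isolated. Choose an open interval $J\subset(0,1)$ whose closure contains none of them, and such that $x(\overline J)$ lies in a chart. In this chart put $y=x-x(t)$, and let $\theta(y)$ be a cutoff equal to one near zero. If its support is small, the tube
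$\{t\in J,\ y\in\operatorname{supp}\theta\}\subset M$
meets the closed geodesic only in the arc $y=0$. Both perturbations below are supported in this tube.

We first change the multiplier. For a nonzero $\chi\in C_0^\infty(J)$ with $\chi\ge0$, and small $\kappa>0$, take
\[
 F=-\kappa\,\chi(t)\,\theta(y)\,\xi(t)\cdot y .
\]
On the arc we have $F=0$ and $\der_xF=-\kappa\chi\xi$. Consequently $(x(t),a(t)\xi(t))$ solves the new equations on $[0,n]$ if $\dot a=\kappa\chi|\xi|_h\,a$. The same curve is thus a closed null geodesic with multiplier
\[
 \mu=\exp\Big(\kappa\int\chi|\xi|_h\,\der t\Big)>1.
\]
We keep the old notation for the new metric and orbit.

It remains to achieve non-degeneracy. The flow preserves the form $\xi\cdot\der x$. The linearised return map on $S^*\Sigma$ therefore preserves the contact hyperplane, and acts on the quotient line by $\mu^{-1}\ne1$. We must remove the eigenvalue $1$ from its restriction $D$ to the hyperplane. For $d=1$ there is nothing to do.

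In coordinates, the contact hyperplane at time $t$ consists of the variations $(y,\zeta)$ of $(x,\xi)$ with $\xi(t)\cdot y=0$, where $\zeta$ is taken modulo $\R\xi(t)$. We call the solutions of the linearised equations in these hyperplanes Jacobi fields. Two times are conjugate if a nonzero Jacobi field has $y=0$ at both. Since $\partial_\xi^2H$ is positive definite modulo $\R\xi$, the times conjugate to a given one are isolated; this is the usual statement for null geodesics \cite[Chapter 10]{BEE}. Choose $\tau_1<\tau_2$ in $J$ such that $\tau_2$ is conjugate neither to $\tau_1$ nor to $\tau_1+n$.

For $z\in\R$ and a new function $\chi\in C_0^\infty(J)$, take
\[
 F=-\frac{z\,\chi(t)\,\theta(y)\,y\cdot y}{2|\xi(t)|_h}.
\]
This vanishes to second order on the arc, so the orbit and its multiplier are unchanged. The only effect on the linearised equations is an additional term $z\chi(t)y$ in $\dot\zeta$. Denote the resulting return map on the hyperplane by $D_{z,\chi}$.

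Consider first the limiting case $\chi=\delta_{\tau_1}+\delta_{\tau_2}$, in which $\zeta$ jumps by $zy$ at the two times. A fixed vector of the return map gives unperturbed Jacobi fields on $[\tau_1,\tau_2]$ and $[\tau_2,\tau_1+n]$ with boundary values
\[
 y_1=y(\tau_1)=y(\tau_1+n),\qquad y_2=y(\tau_2).
\]
By non-conjugacy these fields are determined linearly by $(y_1,y_2)$. The jump conditions therefore take the form
\[
 z\,y_k=S_k(y_1,y_2)\mod\R\xi(\tau_k),\qquad k=1,2,
\]
with linear maps $S_k$ independent of $z$. As $\xi(\tau_k)\cdot y_k=0$, the class of $y_k$ modulo $\R\xi(\tau_k)$ has the same Euclidean norm as $y_k$. For sufficiently large $z=z_0$ this forces $y_1=y_2=0$, and the fixed vector is zero.

The return maps for smooth approximations of the two delta measures converge to the one just considered. We can thus fix $\chi\in C_0^\infty(J)$ with $\det(D_{z_0,\chi}-1)\ne0$. The function $z\mapsto\det(D_{z,\chi}-1)$ extends to an entire function that is not identically zero. It is therefore nonzero for all sufficiently small $z\ne0$.
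\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:resonance}]
By the implicit function theorem a non-degenerate fixed point persists under perturbation, and its multiplier varies continuously. Thus $\calR$ is open. Along a closed null geodesic with multiplier greater than one, $|\xi(t)|$ grows exponentially. By \eqref{eq:beam} so does $\calE$, and by \eqref{eq:affine} the future affine length $\int_0^\infty N|\xi|_h^{-1}\,\der t$ is finite.

The approximation statement follows from Theorem~\ref{thm:closing} and Proposition~\ref{prop:perturb}, because a change of lapse adds a multiple of $\der t^2$ to the metric. If $\calE(n)=O(n\log n)$, then \eqref{eq:beam} implies \eqref{eq:divergent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
 \mathcal O=(\calR\cap\calN)\cup\big(\calN\setminus\overline{\calR\cap\calN}\big).
\]
This set is open and dense in $\calN$. On its first part $\calE$ grows exponentially. By Corollary~\ref{cor:resonance} and lapse invariance, every metric in $\calN$ satisfying \eqref{eq:divergent} lies in the closure of $\calR\cap\calN$. Hence $\sum_nm_g(n)^{-1}<\infty$ on the second part, and \eqref{eq:beam} gives \eqref{eq:summable} there as well.

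It follows from \eqref{eq:summable} that $\calE(n)/(n\log n)$ is unbounded. The assertion about individual solutions is the Banach--Steinhaus theorem, applied to the operators sending the Cauchy data to $(n\log n)^{-1/2}(\partial_tu(n),\nabla u(n))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:isotropic}]
The metrics $c^2\der t^2-h$ with fixed $h$ form a lapse invariant set. With $e^\alpha=c$ and $V=0$ we have $c^2P=\partial_t^2-\Div_h(c^2\grad_h\,\cdot\,)$. Let $\mathcal O$ be the open and dense set of speeds provided by Theorem~\ref{thm:main}. Rescaling time turns the equation with frequency $\omega$ into the one with frequency one and speed $c/\omega$. It is thus unstable if $c\in\omega\mathcal O$. If $c$ lies in the intersection of these sets over all rational $\omega>0$, then $\{\omega:c/\omega\in\mathcal O\}$ is open and dense.
\end{proof}

\appendix
\section{Energy of Gaussian beams}\label{app:beams}

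The relation between the energy of a beam and the frequency of its ray is well known; see \cite{Sbierski}. We include a proof of \eqref{eq:beam} because the constant must be independent of $n$.

Fix $n$ and a null geodesic $\gamma$ crossing $[0,n]\times\Sigma$, with orbit $(x(t),\xi(t))$. The Gaussian beam construction \cite{Ralston,Sbierski} gives smooth complex functions $a$ and $\psi$ with the following properties. The amplitude $a$ is supported near $\gamma$ and does not vanish on it. On $\gamma$ the phase $\psi$ is real and $\der\psi=\dot\gamma^\flat$. On the support of $a$, $\operatorname{Im}\psi$ is bounded below by a positive multiple of $\dist(x,x(t))^2$. Finally,
\[
 v_\lambda=\lambda^{d/4-1}a\,e^{\rmi\lambda\psi}
 \quad\text{satisfies}\quad
 \|Pv_\lambda\|_{L^2([0,n]\times\Sigma)}=O(\lambda^{-1/2}),\qquad\lambda\to\infty .
\]

By Laplace's method, the measures $\lambda^2|v_\lambda(t)|^2e^\alpha\,\der\mathrm{vol}_h$ converge to $q(t)\delta_{x(t)}$ with $q(t)>0$. In particular $\|v_\lambda(t)\|_{L^2}=O(\lambda^{-1})$. Also $\der v_\lambda=\rmi\lambda v_\lambda\,\der\psi+O_{L^2}(\lambda^{-1})$, and $\dot\gamma^\flat=H\,\der t-\xi$ has size comparable to $|\xi|_h$. Hence
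\begin{equation}\label{eq:beamenergy}
 C_1^{-1}q(t)|\xi(t)|_h^2\le\lim_{\lambda\to\infty}E_{v_\lambda}(t)\le C_1q(t)|\xi(t)|_h^2 .
\end{equation}
By periodicity, $C_1$ depends only on $g$ and $\alpha$.

Let $\nu$ be the future unit normal of the slices, and consider the charge
\[
 Q_\lambda(t)=\operatorname{Im}\int_{\{t\}\times\Sigma}\overline{v_\lambda}\,(\nu v_\lambda)\,e^\alpha\,\der\mathrm{vol}_h .
\]
Since $g(\nu,\dot\gamma)=|\xi|_h$, we have $\lambda Q_\lambda(t)\to q(t)|\xi(t)|_h$. Green's formula bounds $|Q_\lambda(n)-Q_\lambda(0)|$ by a multiple of $\|v_\lambda\|_{L^2}\|Pv_\lambda\|_{L^2}=O(\lambda^{-3/2})$. Therefore
\[
 q(n)|\xi(n)|_h=q(0)|\xi(0)|_h .
\]

By the energy estimate on $[0,n]$, the exact solution with the Cauchy data of $v_\lambda$ differs from $v_\lambda$ by $O(\lambda^{-1/2})$ in $\calH$. Letting $\lambda\to\infty$ for fixed $n$, and using \eqref{eq:beamenergy} at both ends, we obtain
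\[
 \calE(n)\ge C_1^{-2}\,\frac{|\xi(n)|_h}{|\xi(0)|_h}.
\]
Taking the supremum over $\gamma$ proves \eqref{eq:beam}.

\end{document}
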